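\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\CP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Curves with no short uniformization by radicals}
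\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a very general curve of genus $g$. Zariski conjectured that for $g\geq 7$, the function field of $X$ is not contained in any extension of $\C(t)$ by radicals. We do not prove the conjecture, but we show that such an extension needs at least $\sqrt{g+4}-2$ radicals of prime order, whatever the primes are. More generally, we bound from below the length of chains of orbits in the monodromy group of any map $C\to\CP^1$, where $C$ is a curve that maps non-trivially to $JX$ or to a very general abelian variety of dimension $g$. As an application, the degree of such a map grows faster than any polynomial in $g$, unless its monodromy involves large alternating groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Varieties are complex unless another field is specified. Let $t\colon C\to\CP^1$ be a non-constant map from a smooth projective connected curve, and let $G$ be its monodromy group, acting on a general fibre $\Omega$. We define the \emph{length} $\ell(t)$ as the largest $n$ for which there are $a\in\Omega$ and subgroups $H_0\subset\dots\subset H_n$ of $G$ with
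\begin{equation}\label{eq:chain}
H_0a\subsetneq H_1a\subsetneq\dots\subsetneq H_na .
\end{equation}
A cyclic covering of prime degree has length one, and the length is subadditive under composition, see Lemma \ref{lem:length}. We prove that the length is large whenever $JC$ has a very general Jacobian of large dimension as an isogeny factor.

\begin{theorem}\label{thm:main}
Let $X$ be a very general curve of genus $g\geq 2$, and let $C$ be a smooth projective connected curve with a non-constant morphism $C\to JX$. Then every non-constant map $t\colon C\to\CP^1$ satisfies
\[
\ell(t)\geq\sqrt{g+4}-2 .
\]
\end{theorem}

There is no assumption on the genus of $C$, nor on the degree or the ramification of either map.

Zariski \cite{zariski} proved that a general curve of genus at least seven has no map to $\CP^1$ with solvable monodromy group; see \cite{GS} for much finer results on the groups that do occur. He conjectured that such a curve is not even dominated by a curve with a solvable map to $\CP^1$. In classical language, it should not be \emph{algebraically uniformized by radicals}. The conjecture is discussed by Pirola and Schlesinger \cite{PS} and by Pirola, Rizzi and Schlesinger \cite{PRS}, who show by examples that a curve with no solvable map to $\CP^1$ can be dominated by a curve that has one.

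The count of moduli behind Zariski's theorem does not extend to the conjecture, because the dominating curve may have arbitrarily large genus. To our knowledge, the only obstruction in the literature that applies to all dominating curves is the gonality bound $\deg t\geq\lfloor (g+3)/2\rfloor$. It shows that about $\log_2g$ square roots are needed, and it says nothing about the number of radicals of large order. Theorem \ref{thm:main} gives the following.

\begin{corollary}\label{cor:radicals}
Let $\C(t)=F_0\subset F_1\subset\dots\subset F_n$ be fields such that $F_i$ is obtained from $F_{i-1}$ by adjoining a $p_i$-th root of an element, for some prime $p_i$. If $F_n$ contains the function field of a very general curve of genus $g\geq 2$, then $g\leq n^2+4n$.
\end{corollary}

The same bound holds for abelian varieties.

\begin{theorem}\label{thm:abelian}
The conclusion of Theorem \ref{thm:main} remains true if $JX$ is replaced by a very general polarized abelian variety of dimension $g\geq 2$, of any polarization type.
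\end{theorem}

Pirola \cite{pirola} showed that a very general abelian variety of dimension $g\geq 3$ contains no hyperelliptic curve. Voisin \cite{voisin} proved that the least gonality of a curve on it tends to infinity with $g$, and Martin \cite{martin} obtained the linear bound $\lceil 2g/3\rceil+1$. For solvable pencils we get a bound that is larger than any polynomial.

\begin{corollary}\label{cor:solvable}
Let $A$ be a very general Jacobian or a very general polarized abelian variety of dimension $g\geq 2$. Let $C\to A$ be a non-constant morphism from a smooth projective connected curve, and let $t\colon C\to\CP^1$ be a map of degree $k\geq 1$.
\begin{enumerate}
\item\label{item:solvable} If the monodromy group of $t$ is solvable, then $k\geq 2^{\frac{4}{13}(\sqrt g-2)}$.
\item\label{item:alternating} Write $t$ as a composition of indecomposable maps, and let $M\geq 4$. If no alternating group $\mathfrak A_m$ with $m>M$ is a composition factor of the monodromy group of one of these maps, then
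\[
(M+\log_2k)\log_2k\geq\sqrt g-2 .
\]
\end{enumerate}
\end{corollary}

Thus, if such curves carry pencils of degree polynomial in $g$, these pencils must involve alternating groups whose degree is at least a constant times $\sqrt g/\log g$.

\begin{remark}
Zariski's conjecture itself is not proved here. Every step of our argument lowers the genus of $X$, so for fixed $g$ it cannot exclude towers of arbitrary length. We also do not know whether the square root in Theorem \ref{thm:main} is necessary. Since $\ell(t)\leq\deg t-1$, a pencil of minimal degree on $X$ has length at most $(g+1)/2$.
\end{remark}

\subsection{Outline of the argument}

Let $Y\to\CP^1$ be the Galois closure of $t$. Each sheet $a\in\Omega$ gives a morphism $\psi_a\colon Y\to JX$. We degenerate $X$ to an irreducible nodal curve with normalization $X'$, and consider the components of the limit of $Y$ that map non-trivially to $JX'$. If the stabilizer of one of them is not transitive on $\Omega$, then we find a covering of smaller length for $X'$, and induction applies. The task is to show that this happens after a controlled number of degenerations.

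Suppose that all these stabilizers are transitive. A first degeneration, in which points $p$ and $q$ are glued, produces a point $y$ at which a linear combination of the $\psi_a(y)$ is a non-zero multiple of $p-q$. The points $p$ and $q$ are very general on $X'$. In the next degeneration we can therefore send them into two new nodes, at rates that are independent over $\Q$. The tropical position of the linear combination is then a point of $\R^2$ that lies on no rational line. On the other hand, a balanced tree in $\R^2$ with integral slopes and integral endpoints is contained in a union of rational lines. Since $\CP^1$ degenerates to a tree, the local monodromy must move one of the sheets involved to a sheet that was unrelated to it before. Hence an orbit of a subgroup of $G$ grows. The process can be repeated, but the orbit can grow at most $\ell(t)$ times. So the length drops before the genus has dropped by more than $2\ell(t)+3$, and the theorem follows by summation.

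The technique of degenerating to a nodal curve and moving the extension class $p-q$ goes back to Bardelli and Pirola \cite{BP}; see also \cite{NP,dGFS}. The statement on trees is a tropical analogue of Pirola's rigidity theorem \cite{pirola}, and its proof uses the conservation law known as the tropical Menelaus theorem \cite{mikhalkin}. The specialization map in Section \ref{sec:specialization} is an elementary form of the uniformization of Jacobians \cite{BL}, in the spirit of the metrized complexes of Amini and Baker \cite{AB}.

\subsection{Conventions}\label{sec:conventions}

Curves are smooth, projective and connected, unless they are called stable or nodal. A pointed curve $(X,\Sigma)$ over an algebraically closed field of characteristic zero is \emph{very general} if its moduli point lies over the generic point of the moduli space $M_{g,n}$ over $\Q$. Over $\C$, this excludes a countable union of proper closed subsets. We use the same definition for polarized abelian varieties. An unpointed curve of genus one is very general if its $j$-invariant is transcendental.

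We write $\Lambda_\Sigma\subset JX$ for the subgroup generated by the differences of points of $\Sigma$. If $(X,\Sigma)$ is very general of positive genus, then $\End(JX)=\Z$, and no non-zero divisor supported on $\Sigma$ is principal.

\section{Preliminaries}

This section collects the facts on permutation groups, graphs and non-archimedean curves that are used later.

\subsection{The length of a permutation group}

For a finite group $G$ acting transitively on a set $\Omega$, let $\ell(G,\Omega)$ be the largest $n$ for which there is a chain \eqref{eq:chain}. It depends only on the image of $G$ in $\Sym(\Omega)$, and it vanishes if and only if $|\Omega|=1$.

\begin{lemma}\label{lem:length}
The following assertions hold.
\begin{enumerate}
\item\label{item:trivial} We have $\ell(G,\Omega)\leq|\Omega|-1$. Moreover, $\ell(G,\Omega)$ is at most the number of prime factors of $|G|$, counted with multiplicity.
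\item\label{item:drop} If $\Omega'$ is an orbit of a subgroup $H\subset G$, then $\ell(H,\Omega')\leq\ell(G,\Omega)$. The inequality is strict if $\Omega'\neq\Omega$.
\item\label{item:subadditive} If $t_1\colon C\to C'$ and $t_2\colon C'\to C''$ are finite maps of curves, then the length of the monodromy group of $t_2\circ t_1$ is at most the sum of the lengths of the monodromy groups of $t_1$ and $t_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item \eqref{item:trivial} holds because both the orbits and the subgroups in \eqref{eq:chain} increase strictly. For item \eqref{item:drop}, a chain for $H$ is a chain for $G$, and it can be extended by $G$ if $\Omega'\neq\Omega$.

For item \eqref{item:subadditive}, let $G$ act on a general fibre $\Omega$ of $t_2\circ t_1$, consider a chain \eqref{eq:chain}, and put $b=t_1(a)$. The stabilizer $G_b$ acts on $t_1^{-1}(b)$ through the monodromy group of $t_1$. We have $|H_ia|=|H_ib|\cdot|(H_i\cap G_b)a|$. At each step of the chain, one of the two orbits on the right therefore grows.
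\end{proof}

\subsection{Graphs whose quotient is a tree}

Graphs are finite, connected and metric, and may have loops. We write $\bar e$ for the opposite of an oriented edge $e$. A \emph{cycle} with values in an abelian group $M$ is a function $w$ from the oriented edges to $M$, such that $w(\bar e)=-w(e)$ and such that the values on the edges leaving any given vertex add up to zero.

\begin{lemma}\label{lem:cycle}
Let a finite group $H$ act on a graph $\Gamma$, and assume that $\Gamma/H$ is a tree. Then every $H$-invariant cycle with values in a $\Q$-vector space $M$ is zero.
\end{lemma}

\begin{proof}
The invariant cycles form the group $H_1(\Gamma,M)^H\cong H_1(\Gamma/H,M)=0$.
\end{proof}

A \emph{graph with ends} is a graph $\Gamma$ with a non-empty set of univalent vertices, called ends. A continuous function $F\colon\Gamma\to\R^r$ is \emph{balanced} if it is affine on each oriented edge $e$, with slope $\nu(e)\in\Z^r$, and if the outgoing slopes add up to zero at each vertex that is not an end. By the maximum principle, a balanced function that vanishes at all ends is zero. A \emph{rational line} in $\R^2$ is an affine line defined over $\Q$.

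\begin{lemma}\label{lem:rigid}
Let a finite group $H$ act isometrically on a graph with ends $\Gamma$, and assume that $\Gamma/H$ is a tree. Let $F\colon\Gamma\to\R^2$ be balanced and $H$-invariant, with values in $\Z^2$ at the ends. Then every value of $F$ lies on a rational line.
\end{lemma}

\begin{proof}
For an oriented edge $e$, the number $\mu(e)=\det(F(w),\nu(e))$ does not depend on the point $w\in e$. We have $\mu(\bar e)=-\mu(e)$. At a vertex that is not an end, the numbers $\mu(e)$ add up to zero because $F$ is balanced. If $e$ leaves an end, then $\mu(e)\in\Z$. Thus $\mu$ defines an $H$-invariant cycle with values in $\R/\Q$, and Lemma \ref{lem:cycle} shows that all $\mu(e)$ are rational.

If $\nu(e)\neq0$, then $F$ maps the closed edge $e$ into the rational line $\det(-,\nu(e))=\mu(e)$. On the other edges $F$ is constant. As $\Gamma$ is connected, each value of $F$ is attained at an end or on an edge with non-zero slope.
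\end{proof}

\subsection{Non-archimedean curves}\label{sec:berkovich}

Let $\K$ be the field of Hahn series with complex coefficients and real exponents, and let $v$ be its valuation. This field is complete and algebraically closed, with residue field $\C$ and value group $\R$, and it has the cardinality of $\C$. For a curve $Y$ over $\K$, we denote the Berkovich analytification by $Y^\an$. We use the following standard facts, see \cite{berkovich,BPR,ABBR}.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B:residue} A point $\eta\in Y^\an$ of type two has a residue curve $Y_\eta$ over $\C$. The closed points of $Y_\eta$ correspond to the branches of $Y^\an$ at $\eta$. If $\varphi\colon Y\to X$ is non-constant and $\xi\in X^\an$ has type two, then $\varphi^{-1}(\xi)$ is a finite set of points of type two. For each $\eta\in\varphi^{-1}(\xi)$ there is a finite map $\varphi_\eta\colon Y_\eta\to X_\xi$, which describes the effect of $\varphi$ on branches.

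\item\label{B:slope} Let $f$ be a non-zero meromorphic function near $\eta$, scaled so that $v(f(\eta))=0$, with reduction $\bar f\in\C(Y_\eta)$. The slope of $v(f)$ along the branch $y'\in Y_\eta$ is $\ord_{y'}\bar f$.

\item\label{B:units} If $f$ is invertible on an open disc, then $v(f)$ is constant. If $f$ is invertible on an open annulus with coordinate $z$, then $v(f)$ is an affine function of $v(z)$ with integral slope.

\item\label{B:skeleton} Let a finite group $G$ act on $Y$. Every finite set of points of type two lies in a $G$-stable \emph{vertex set}, that is, a finite set $V$ of points of type two such that $Y^\an\setminus V$ is a disjoint union of open discs and finitely many open annuli. The associated skeleton $\Gamma\subset Y^\an$ is a graph with one edge for each annulus. The group $G$ acts isometrically on $\Gamma$, and $Y^\an$ retracts onto $\Gamma$. An oriented edge $e$ leaving $\eta\in V$ determines a point $y_e\in Y_\eta$.
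\end{enumerate}

Suppose in addition that $Y/G\cong\CP^1$. Then $Y^\an/G=\CP^{1,\an}$ contains no circle, so $\Gamma/G$ is a tree. Moreover, if $G_\eta$ denotes the stabilizer of $\eta$, then $Y_\eta/G_\eta\cong\CP^1$. Indeed, in residue characteristic zero the extension of residue fields is Galois, and the decomposition group surjects onto its Galois group.

\subsection{Degenerations of very general curves}

Let $X'$ be a complex curve of positive genus, with distinct points $p_1,q_1,\dots,p_r,q_r$. We say that a curve $X$ over $\K$ has \emph{standard reduction} $(X',p_i,q_i)$ if its stable reduction is obtained from $X'$ by gluing $p_i$ to $q_i$ for each $i$, and each node has thickness one.

In this case there is a point $\xi\in X^\an$ with residue curve $X'$. The components of $X^\an\setminus\{\xi\}$ are open discs $D_{x'}$, one for each point $x'\in X'$ other than the $p_i$ and $q_i$, and open annuli $A_1,\dots,A_r$. We choose a coordinate $z_i$ on $A_i$ such that $s_i=v(z_i)$ takes values in $(0,1)$ and tends to $0$ along the branch $p_i$ and to $1$ along the branch $q_i$.

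Fix real numbers $\alpha_1,\alpha_2\in(0,1)$ such that $1,\alpha_1,\alpha_2$ are linearly independent over $\Q$.

\begin{lemma}\label{lem:degenerate}
Let $(X,P_1,\dots,P_n)$ be a very general pointed complex curve of genus $g$. Assume that either $r=1$ and $n=0$, or $r=2$ and $n\geq2$, and that $g>r$. After transport along a suitable field isomorphism $\C\cong\K$, the curve $X$ has standard reduction $(X',p_i,q_i)_{1\leq i\leq r}$, and the following holds.
\begin{enumerate}
\item If $r=2$, then $P_i\in A_i$ and $s_i(P_i)=\alpha_i$ for $i=1,2$, and $P_j$ lies in a disc $D_{P_j'}$ for $j\geq3$.
\item The points $p_i$, $q_i$ and $P'_j$ are distinct. If $\Sigma'$ denotes the set of these points, then $(X',\Sigma')$ is very general.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a very general pointed curve $(X',\Sigma')$ of genus $g-r$. If $r=1$, let $X_0$ be obtained by gluing $p_1$ to $q_1$. If $r=2$, let $X_0$ be the stable pointed curve obtained by joining $p_i$ to $q_i$ through a rational component that carries the $i$-th marked point, for $i=1,2$; the other marked points are the $P'_j$.

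Choose an \'etale chart of $\overline{\mathcal M}_{g,n}$ at $X_0$, with local coordinates that include the smoothing parameters of the nodes. The $\K$-points of the chart that reduce to $X_0$ form an open polydisc. Prescribe the valuations of the smoothing parameters to be $1$ if $r=1$, and to be $\alpha_i$ at $p_i$ and $1-\alpha_i$ at $q_i$ if $r=2$. This defines a non-empty open subset of the polydisc. The points that are not very general lie on countably many proper subvarieties, each of which is nowhere dense. By Baire's theorem, the open subset contains a very general point. The corresponding pointed curve has the required reduction, since forgetting the marked points contracts each rational component to a node of thickness $\alpha_i+(1-\alpha_i)=1$.

This pointed curve and the given one define embeddings of the function field $\Q(M_{g,n})$ into $\K$ and $\C$. Both fields are algebraically closed, of the same transcendence degree over $\Q(M_{g,n})$. So they are isomorphic over this subfield, and such an isomorphism identifies the two pointed curves.
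\end{proof}

\section{Specializing maps to the Jacobian}\label{sec:specialization}

Throughout this section, $X$ is a curve over $\K$ with standard reduction $(X',p_i,q_i)_{1\leq i\leq r}$, and we assume that the pointed curve $(X',p_i,q_i)$ is very general. We describe the limit of a map from a curve to $JX$.

\subsection{The specialization homomorphism}

Give $\Pic X'$ the discrete topology, let $\epsilon_1,\dots,\epsilon_r$ be the standard basis of $\R^r$, and put
\[
\E=\left(\R^r\times\Pic X'\right)\big/\left\langle(\epsilon_i,\,p_i-q_i)\mid 1\leq i\leq r\right\rangle .
\]
The two projections induce homomorphisms
\[
\tau\colon\E\longrightarrow\R^r/\Z^r\quad\text{and}\quad
\kappa\colon\E\longrightarrow\Pic X'/\langle p_i-q_i\mid 1\leq i\leq r\rangle .
\]
Since the classes $p_i-q_i$ are linearly independent, both $\R^r$ and $\Pic X'$ embed into $\E$. We regard them as subgroups. Then $\R^r=\ker\kappa$ is the identity component of $\E$, and $\Pic X'=\ker\tau$. These subgroups meet in $\Z^r$, and in $\E$ we have
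\begin{equation}\label{eq:lattice}
\textstyle\sum_i m_i\epsilon_i=\sum_im_i(q_i-p_i)\qquad\text{for } (m_1,\dots,m_r)\in\Z^r.
\end{equation}

Define a continuous map $\rho\colon X^\an\setminus\{\xi\}\to\E$ by
\[
\rho(x)=(0,x')\ \text{ for }x\in D_{x'},\qquad
\rho(x)=(s_i(x)\epsilon_i,\,p_i)\ \text{ for }x\in A_i .
\]
For every $x'\in X'$, including the points $p_i$ and $q_i$, the limit of $\rho$ at $\xi$ along the branch $x'$ is $(0,x')$.

\begin{lemma}\label{lem:rho}
The additive extension of $\rho$ to divisors induces a homomorphism $\rho\colon\Pic X\to\E$.
\end{lemma}

\begin{proof}
Let $f$ be a non-zero rational function on $X$, scaled so that $v(f(\xi))=0$. The part of $\dv f$ in a disc $D_{x'}$ has degree $\ord_{x'}\bar f$.

Let $\sum m_x\,x$ be the part of $\dv f$ in $A_i$, and put $b=\ord_{p_i}\bar f$ and $c=\ord_{q_i}\bar f$. On the skeleton of $A_i$, the function $v(f)$ is piecewise affine in $s_i$ and tends to zero at both ends. By \ref{B:slope}, its initial slope is $b$ and its final slope is $-c$. By the theory of Newton polygons, each point $x$ lowers the slope by $m_x$ at $s_i(x)$. Hence
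\[
\textstyle\sum m_x=b+c\quad\text{and}\quad b-\sum m_x(1-s_i(x))=0 .
\]
It follows that $\sum m_xs_i(x)=c$. So this part of $\dv f$ is sent to
\[
(c\,\epsilon_i,(b+c)p_i)=(0,b\,p_i+c\,q_i).
\]
Altogether, $\rho(\dv f)=(0,\dv\bar f)=0$.
\end{proof}

\subsection{The limit of a curve in the Jacobian}

We call a morphism $\psi\colon Y\to JX$ from a curve over $\K$ \emph{split} if $\psi=\sum_jm_j\varphi_j$ for some morphisms $\varphi_j\colon Y\to X$, possibly constant, and some integers $m_j$ with sum zero. As $X^{g}$ surjects onto $JX$, where $g$ is the genus of $X$, every $\psi$ becomes split on a finite covering of $Y$.

\begin{proposition}\label{prop:limit}
Let $\psi=\sum_jm_j\varphi_j\colon Y\to JX$ be split, and let $V$ be a vertex set of $Y$ that contains all the sets $\varphi_j^{-1}(\xi)$.
\begin{enumerate}
\item\label{item:edges} The function $\rho\circ\psi\colon Y(\K)\to\E$ is constant on each disc of $Y^\an\setminus V$. On the annulus of an oriented edge $e$, it has the form $\gamma+s\cdot\nu(e)$, where $\gamma\in\E$ and $\nu(e)\in\Z^r$, and where $s$ is the position of the retraction on $e$.
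\item\label{item:vertices} For $\eta\in V$ and $y'\in Y_\eta$, let $\psi_\eta(y')\in\E$ be the limit of $\rho\circ\psi$ along the branch $y'$. Then $\psi_\eta=(c,\bar\psi_\eta)$ for some $c\in\R^r$ and some morphism $\bar\psi_\eta\colon Y_\eta\to JX'$. In particular, $\tau\circ\psi_\eta$ is constant.
\item\label{item:balanced} We have $\sum_e\nu(e)=0$, where $e$ runs through the edges leaving $\eta$.
\item\label{item:positive} If $r=1$, then $\sum_e\nu(e)\,\bar\psi_\eta(y_e)=m\,(p_1-q_1)$ for an integer $m\geq0$, and $m>0$ if $\psi_\eta$ is non-constant.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi$ be one of the $\varphi_j$. It maps each component of $Y^\an\setminus V$ into a component of $X^\an\setminus\{\xi\}$. If the latter is a disc, then $\rho\circ\varphi$ is constant. If it is $A_i$, we apply \ref{B:units} to $z_i\circ\varphi$. This proves item \eqref{item:edges}. Let $\nu_\varphi(e)\in\Z^r$ be the slope of $\rho\circ\varphi$ along $e$.

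Fix $\eta\in V$. Suppose first that $\varphi(\eta)\neq\xi$. Then $\rho\circ\varphi$ is continuous at $\eta$, so it has the same limit along all branches. For each $i$, the divisor $\sum_e\nu_\varphi(e)_i\,y_e$ on $Y_\eta$ is principal. Indeed, it is zero unless $\varphi(\eta)\in A_i$, and in that case we apply \ref{B:slope} to $z_i\circ\varphi$.

Suppose next that $\varphi(\eta)=\xi$. The limit of $\rho\circ\varphi$ along $y'$ is then $(0,\varphi_\eta(y'))$. Choose a rational function $f$ on $X$ with $v(f(\xi))=0$, whose reduction has a simple zero at $p_i$. Then $v(f)=s_i$ near the end $p_i$ of $A_i$. Applying \ref{B:slope} to $f\circ\varphi$, we see that the slope of $s_i\circ\varphi$ along a branch $y'\in\varphi_\eta^{-1}(p_i)$ is the ramification index of $\varphi_\eta$ at $y'$. The same argument applies to $q_i$ and $1-s_i$. Hence
\[
\textstyle\sum_e\nu_\varphi(e)_i\,y_e=\varphi_\eta^*(p_i-q_i).
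\]

Summing over $j$ gives items \eqref{item:vertices} and \eqref{item:balanced}. More precisely, let $I$ be the set of $j$ with $\varphi_j(\eta)=\xi$, and consider
\[
h=\sum_{j\in I}m_j(\varphi_{j,\eta})_*\colon JY_\eta\longrightarrow JX',\qquad
h^\dagger=\sum_{j\in I}m_j\varphi_{j,\eta}^*\colon JX'\longrightarrow JY_\eta .
\]
Then $h$ is the homomorphism induced by $\bar\psi_\eta$, and $\sum_e\nu(e)_i\,y_e$ has class $h^\dagger(p_i-q_i)$. For $r=1$, the sum in item \eqref{item:positive} is therefore $hh^\dagger(p_1-q_1)$. The maps $h$ and $h^\dagger$ are adjoint with respect to the principal polarizations, and $\End(JX')=\Z$. So $hh^\dagger$ is a non-negative integer, which is positive if $h\neq0$.
\end{proof}

Note that $\nu(e)$ and $\psi_\eta$ are determined by $\rho\circ\psi$. They do not depend on the way in which $\psi$ is written as a sum.

\section{Moving the nodes}

In this section we prove Propositions \ref{prop:start} and \ref{prop:step}, the two degeneration steps on which the main theorem rests.

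\subsection{Systems of conjugate maps}

It is convenient to work with the Galois closure of a covering and with all of its sheets at once.

\begin{definition}
A \emph{system} on a curve $X$ consists of a curve $Y$, a finite set $\Omega$, a finite group $G$ acting on $Y$ and on $\Omega$, and non-constant morphisms $\psi_a\colon Y\to JX$ for $a\in\Omega$. We require that $Y/G\cong\CP^1$, that $G$ is transitive on $\Omega$, and that
\[
\psi_{\sigma a}(\sigma y)=\psi_a(y)\qquad\text{for all }\sigma\in G,\ a\in\Omega,\ y\in Y.
\]
The actions need not be faithful. The \emph{permutation group} of the system is the image of $G$ in $\Sym(\Omega)$, and its \emph{length} is $\ell(G,\Omega)$.
\end{definition}

The length of a system is positive. Otherwise $\Omega$ would consist of one element $a$, and $\psi_a$ would factor through $\CP^1$.

\begin{definition}
A \emph{marked system} on a pointed curve $(X,\Sigma)$ is a system on $X$, together with a point $y\in Y$ and integers $(n_a)_{a\in\Omega}$ such that
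\[
\sum_an_a=0\quad\text{and}\quad\sum_an_a\psi_a(y)\in\Lambda_\Sigma\setminus\{0\}.
\]
It determines an equivalence relation on $\Omega$, where $a\sim b$ if $\psi_a(y)-\psi_b(y)\in\Lambda_\Sigma$.
\end{definition}

\subsection{Reduction of a system}\label{sec:reduction}

Consider a system on a very general curve $X$, and transport it to $\K$ as in Lemma \ref{lem:degenerate}. Choose a Galois covering $\tilde Y\to\CP^1$ that dominates $Y$ and on which all $\psi_a$ are split. Replace $Y$ by $\tilde Y$, and $G$ by its fibre product with $\operatorname{Gal}(\tilde Y/\CP^1)$ over $\operatorname{Gal}(Y/\CP^1)$. If the system is marked, lift the point $y$. This changes neither the permutation group nor the points $\psi_a(y)$. We may thus assume that all $\psi_a$ are split.

Choose a $G$-stable vertex set $V$ to which Proposition \ref{prop:limit} applies for every $\psi_a$, and let $\Gamma$ be its skeleton. We obtain slopes $\nu_a(e)\in\Z^r$ and maps $\psi_{a,\eta}\colon Y_\eta\to\E$, compatibly with the action of $G$. Call $\eta\in V$ \emph{active} if $\psi_{a,\eta}$ is non-constant for some $a$.

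\begin{lemma}\label{lem:active}
There is an active vertex. If $\psi_{a,\eta}$ is non-constant and $\Omega'=G_\eta a$, then there is $c\in\R^r$ with
\[
\psi_{b,\eta}=(c,\psi'_b)\qquad\text{for all }b\in\Omega',
\]
and $(Y_\eta,\Omega',G_\eta,(\psi'_b))$ is a system on $X'$.
\end{lemma}

\begin{proof}
Suppose that no vertex is active. By Proposition \ref{prop:limit}, the function $\rho\circ\psi_a$ then factors through a continuous map $\Gamma\to\E$. This map takes values in a coset of $\R^r$, and its slopes add up to zero at every vertex. By the maximum principle, it is constant. As $JX$ is simple, it is generated by the differences of points of $\psi_a(Y)$. So $\rho$ vanishes on $JX$. This is absurd, because $\rho$ is not constant on $X(\K)$.

The constant $\tau\circ\psi_{b,\eta}$ is the same for all $b\in\Omega'$, by equivariance. Let $c\in\R^r$ be a lift of it. The morphisms $\psi'_b\colon Y_\eta\to JX'$ are uniquely determined by $c$, so they are permuted by $G_\eta$. In particular, they are all non-constant. Finally, $Y_\eta/G_\eta\cong\CP^1$, see Section \ref{sec:berkovich}.
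\end{proof}

We say that the reduction is \emph{transitive} if $G_\eta$ acts transitively on $\Omega$ for every active vertex $\eta$. If it is not transitive, then Lemmas \ref{lem:active} and \ref{lem:length} give a system of strictly smaller length on $X'$. If it is transitive, then each active vertex $\eta$ gives a system $(Y_\eta,\Omega,G_\eta,(\psi'_a))$ on $X'$, and
\begin{equation}\label{eq:differences}
\psi_{a,\eta}(y')-\psi_{b,\eta}(y')=\psi'_a(y')-\psi'_b(y')\in JX'\subset\ker\tau
\end{equation}
for all $a,b\in\Omega$ and $y'\in Y_\eta$.

\subsection{One node: creating a marking}

\begin{proposition}\label{prop:start}
Consider a system on a very general curve of genus $g\geq2$, with permutation group $\Pi\subset\Sym(\Omega)$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item A very general curve of genus $g-1$ carries a system of smaller length.
\item A very general pointed curve of genus $g-1$ carries a marked system with the same set $\Omega$, whose permutation group is contained in $\Pi$.
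\end{enumerate}
\end{proposition}

\begin{proof}
We apply Section \ref{sec:reduction} with $r=1$, and write $p=p_1$ and $q=q_1$. If the reduction is not transitive, then (a) holds. Assume that it is transitive.

By item \eqref{item:balanced} of Proposition \ref{prop:limit}, the function $e\mapsto\sum_a\nu_a(e)$ is a $G$-invariant cycle on $\Gamma$. As $\Gamma/G$ is a tree, Lemma \ref{lem:cycle} gives
\begin{equation}\label{eq:sumzero}
\textstyle\sum_a\nu_a(e)=0\qquad\text{for every oriented edge }e.
\end{equation}
For an edge $e$ leaving a vertex $\eta$, put
\[
w(e)=\sum_a\nu_a(e)\,\kappa\big(\psi_{a,\eta}(y_e)\big)\in\big(\Pic X'/\langle p-q\rangle\big)\otimes\Q .
\]
The function $\kappa\circ\rho\circ\psi_a$ is constant on each annulus, so $w(\bar e)=-w(e)$. By item \eqref{item:positive} of Proposition \ref{prop:limit}, the values of $w$ add up to zero at each vertex. So $w$ is a $G$-invariant cycle, and hence $w=0$.

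Now let $\eta$ be active. For each edge $e$ leaving $\eta$, put $W(e)=\sum_a\nu_a(e)\psi'_a(y_e)\in JX'$. Since $w=0$, there is an integer $N\geq1$ with $N\cdot W(e)\in\Z(p-q)$ for all these edges. By items \eqref{item:balanced} and \eqref{item:positive} of Proposition \ref{prop:limit}, the sum of the $W(e)$ is a positive multiple of $p-q$, which is not torsion. So $N\cdot W(e)\neq0$ for some $e$. By \eqref{eq:sumzero}, the point $y_e$ and the integers $N\nu_a(e)$ turn the system at $\eta$ into a marked system on $(X',p,q)$.
\end{proof}

\subsection{Two nodes: enlarging an orbit}

\begin{proposition}\label{prop:step}
Consider a marked system on a very general pointed curve $(X,\Sigma)$ of genus $g\geq3$, with permutation group $\Pi\subset\Sym(\Omega)$, integers $(n_a)$ and equivalence relation $\sim$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item A very general curve of genus $g-2$ carries a system of smaller length.
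\item A very general pointed curve of genus $g-2$ carries a marked system with the same set $\Omega$, whose permutation group is contained in $\Pi$. Moreover, there are $\sigma\in\Pi$ and $a\in\Omega$ with $n_a\neq0$, such that the integers $(n'_b)$ and the equivalence relation $\sim'$ of the new marked system have the following properties:
\begin{enumerate}[label=(\roman*)]
\item\label{item:coarser} $b\sim c$ implies $b\sim'c$, for all $b,c\in\Omega$;
\item\label{item:preserves} $\sigma b\sim'b$ for all $b\in\Omega$;
\item\label{item:new} $\sigma a\not\sim a$;
\item\label{item:support} $n'_b=0$ unless $b\in\{a,\sigma a\}$.
\end{enumerate}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ be the marked point, and put $x_b=\psi_b(y)$. Write
\[
\sum_bn_bx_b=\lambda=\sum_j\lambda_jP_j,\qquad\Sigma=\{P_1,\dots,P_n\}.
\]
The divisor $\lambda$ is non-zero of degree zero, so we can number the points in such a way that $\lambda_1\lambda_2\neq0$. We apply Lemma \ref{lem:degenerate} and Section \ref{sec:reduction} with $r=2$. Then
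\begin{equation}\label{eq:generic}
\tau(\rho(\lambda))=(\lambda_1\alpha_1,\lambda_2\alpha_2)\in\R^2/\Z^2 .
\end{equation}
By the choice of $\alpha_1$ and $\alpha_2$, no lift to $\R^2$ of a non-zero multiple of this element lies on a rational line. If the reduction is not transitive, then (a) holds. Assume that it is transitive.

Let $w\in\Gamma$ be the retraction of $y$. If $w$ were an active vertex, then $\tau(\rho(x_b))$ would be independent of $b$ by \eqref{eq:differences}. Since $\sum n_b=0$, this would contradict \eqref{eq:generic}. So $w$ lies in a connected component $U$ of the complement of the active vertices in $\Gamma$.

Let $\hat U$ be the graph with ends obtained from $U$ by adding a separate endpoint for each oriented edge that leaves an active vertex and enters $U$. There is at least one end, by Lemma \ref{lem:active}. Let $H\subset G$ be the stabilizer of $U$. Then $U/H$ injects into the tree $\Gamma/G$, so $\hat U/H$ is a tree.

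No vertex of $U$ is active. By Proposition \ref{prop:limit}, the function $\rho\circ\psi_b$ therefore induces a continuous map
\[
u_b\colon\hat U\longrightarrow\E,\qquad\text{with}\quad u_b(w)=\rho(x_b).
\]
It takes values in a single coset of $\R^2$, and it is balanced after a translation. At the end given by an edge $e$ leaving the active vertex $\eta$, its value is $\psi_{b,\eta}(y_e)$. For $\sigma\in H$, we have $u_{\sigma b}\circ\sigma=u_b$. So $u_{\sigma b}$ and $u_b$ take values in the same coset, and
\begin{equation}\label{eq:samecoset}
u_{\sigma b}-u_b\colon\hat U\longrightarrow\R^2\qquad(\sigma\in H,\ b\in\Omega)
\end{equation}
is a balanced function.

\begin{claim}\label{claim:fold}
There are $\sigma\in H$ and $a\in\Omega$ such that $n_a\neq0$ and $u_{\sigma a}(w)\neq u_a(w)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:fold}]
Consider the $H$-invariant map
\[
F=\sum_{\sigma\in H}\sum_{b\in\Omega}n_b\,u_{\sigma b}\colon\hat U\longrightarrow\E .
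\]
By \eqref{eq:differences} and the equality $\sum n_b=0$, the map $\tau\circ F$ vanishes at the ends. Fix an end $w_0$. Then $F-F(w_0)$ is an $H$-invariant balanced function to $\R^2$, with values in $\Z^2$ at the ends. By Lemma \ref{lem:rigid}, the point $F(w)-F(w_0)$ lies on a rational line.

If the claim were false, we would have $F(w)=|H|\cdot\rho(\lambda)$. Then $F(w)-F(w_0)$ would be a lift of $|H|$ times the element \eqref{eq:generic}, which is a contradiction.
\end{proof}

Fix $\sigma$ and $a$ as in the claim. By the maximum principle, the function $u_{\sigma a}-u_a$ is non-zero at some end, given by an edge $e$ leaving an active vertex $\eta$. Consider the system $(Y_\eta,\Omega,G_\eta,(\psi'_b))$ on $X'$, and put $x'_b=\psi'_b(y_e)$. By \eqref{eq:differences}, the value of $u_{\sigma a}-u_a$ at this end is $x'_{\sigma a}-x'_a$. It is a non-zero element of $\R^2\cap\Pic X'=\Z^2$. By \eqref{eq:lattice}, we get
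\[
x'_{\sigma a}-x'_a=m_1(q_1-p_1)+m_2(q_2-p_2)\in\Lambda_{\Sigma'}\setminus\{0\}.
\]
Put $n'_{\sigma a}=1$, $n'_a=-1$, and $n'_b=0$ for all other $b$. Together with the point $y_e$, these integers define a marked system on $(X',\Sigma')$ that satisfies \ref{item:support}.

Let $\kappa'\colon\E\to\Pic X'/\Lambda_{\Sigma'}$ be induced by $\kappa$. Each function $\kappa'\circ u_b$ is constant. Comparing the values at $w$ and at the chosen end, we find
\[
x'_b-x'_c\equiv\kappa'\big(u_b(w)-u_c(w)\big)=\kappa'\big(\rho(x_b-x_c)\big)\mod\Lambda_{\Sigma'}
\]
for all $b,c\in\Omega$. The homomorphism $\kappa'\circ\rho$ kills $\Lambda_\Sigma$, which proves \ref{item:coarser}. The homomorphism $\kappa'$ kills $\R^2$, so \eqref{eq:samecoset} gives \ref{item:preserves}.

Finally, suppose that \ref{item:new} fails, so that $x_{\sigma a}-x_a$ is the class of a divisor $\sum_j\mu_jP_j$ of degree zero. By \eqref{eq:samecoset}, its image under $\rho$ lies in $\R^2=\ker\kappa$. This means that
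\[
\mu_1p_1+\mu_2p_2+\sum_{j\geq3}\mu_jP'_j=k_1(p_1-q_1)+k_2(p_2-q_2)\quad\text{in }\Pic X'
\]
for some integers $k_1,k_2$. As $(X',\Sigma')$ is very general of positive genus, this is an equality of divisors. The coefficients of $q_1$ and $q_2$ give $k_1=k_2=0$, and so all $\mu_j$ vanish. Thus $x_{\sigma a}=x_a$, which contradicts $u_{\sigma a}(w)\neq u_a(w)$.
\end{proof}

\section{Proof of the main theorem}

We combine the two degeneration steps to bound the genus in terms of the length of a system.

\begin{proposition}\label{prop:main}
If a very general curve of genus $g\geq2$ carries a system of length $\ell$, then $g\leq\ell^2+4\ell$.
\end{proposition}

\begin{proof}
Suppose that the statement is false, and take a counterexample with $\ell$ minimal. Recall that $\ell\geq1$. Let $\Pi\subset\Sym(\Omega)$ be its permutation group. We have
\begin{equation}\label{eq:genus}
g-(2\ell+3)>\ell^2+2\ell-3=(\ell-1)^2+4(\ell-1)\geq0 .
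\end{equation}
Hence no very general curve of genus at least $g-(2\ell+3)$ carries a system of length less than $\ell$. For $\ell=1$ this holds because lengths are positive, and for $\ell\geq2$ it follows from \eqref{eq:genus} and the minimality of $\ell$.

Apply Proposition \ref{prop:start} once, and then apply Proposition \ref{prop:step} $\ell+1$ times. In total the genus drops by $2\ell+3$, so all genera that occur are positive by \eqref{eq:genus}. The systems to which the propositions are applied have permutation groups contained in $\Pi$, and thus length at most $\ell$. By the previous paragraph, alternative (b) holds at every stage.

We obtain marked systems with equivalence relations $\sim_0,\sim_1,\dots,\sim_{\ell+1}$ on $\Omega$. For $1\leq i\leq\ell+1$, let $\sigma_i\in\Pi$ and $a_i\in\Omega$ be the elements provided by the $i$-th application of Proposition \ref{prop:step}. Consider the subgroups
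\[
H_i=\{\sigma\in\Pi\mid\sigma b\sim_ib\ \text{ for all }b\in\Omega\},\qquad 0\leq i\leq\ell+1 .
\]
By \ref{item:coarser} we have $H_{i-1}\subset H_i$, and by \ref{item:preserves} we have $\sigma_i\in H_i$. By \ref{item:new}, the element $\sigma_ia_i$ does not lie in $H_{i-1}a_i$. Therefore
\[
H_{i-1}a_i\subsetneq H_ia_i\qquad\text{for }1\leq i\leq\ell+1.
\]
By \ref{item:support}, we have $a_{i+1}\in\{a_i,\sigma_ia_i\}\subset H_ia_i$ for $i\leq\ell$. It follows by induction that $a_i\in H_{i-1}a_1$ for all $i$. Hence
\[
H_0a_1\subsetneq H_1a_1\subsetneq\dots\subsetneq H_{\ell+1}a_1,
\]
which contradicts $\ell(\Pi,\Omega)=\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\colon C\to JX$ be non-constant. Let $Y\to\CP^1$ be the Galois closure of $t$, with group $G$, and let $\Omega$ be the set of morphisms $a\colon Y\to C$ over $\CP^1$. The action $\sigma a=a\circ\sigma^{-1}$ of $G$ on $\Omega$ is isomorphic to the monodromy action. The maps $\psi_a=f\circ a$ form a system on $X$ of length $\ell(t)$. Proposition \ref{prop:main} gives $g+4\leq(\ell(t)+2)^2$.
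\end{proof}

\section{Radicals and solvable pencils}

It remains to deduce Theorem \ref{thm:abelian} and Corollaries \ref{cor:radicals} and \ref{cor:solvable}.

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
A very general polarized abelian variety is isogenous to a very general principally polarized one. So let $A$ be principally polarized, and let $C\to A$ and $t$ be given. As in the proof of Theorem \ref{thm:main}, we get a curve $Y$ with $Y/G\cong\CP^1$ and an equivariant family of non-constant maps $\psi_a\colon Y\to A$, where $\ell(G,\Omega)=\ell(t)$.

Spread out these data over a finitely generated $\Q$-subalgebra $R\subset\C$. After localizing $R$, we may assume that in every geometric fibre the curve is smooth and connected, its quotient by $G$ is rational, and the maps are non-constant. Since $A$ is very general, the moduli map $\operatorname{Spec}R\to A_{g,\Q}$ is dominant. The complex points of $\operatorname{Spec}R$ thus cover a non-empty Zariski open subset of $A_g(\C)$.

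Let $X$ be a very general curve of genus $g$. The principally polarized abelian varieties isogenous to $JX$ are dense in $A_g(\C)$, because $\operatorname{Sp}_{2g}(\Q)$ is dense in $\operatorname{Sp}_{2g}(\R)$. So some complex fibre of our family is isogenous to $JX$. Composing with an isogeny, we obtain a system on $X$ of length $\ell(t)$, and Proposition \ref{prop:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:radicals}]
Let $C$ be the curve with function field $F_n$. It dominates a very general curve $X$ of genus $g$, and so it maps non-trivially to $JX$. Each extension $F_i/F_{i-1}$ is trivial or cyclic of prime degree. Hence $\ell(t)\leq n$ by Lemma \ref{lem:length}, and Theorem \ref{thm:main} gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:solvable}]
Write $t$ as a composition of indecomposable maps of degrees $d_i\geq2$, so that $k=\prod d_i$. Their monodromy groups $G_i$ are primitive. Theorems \ref{thm:main} and \ref{thm:abelian} and Lemma \ref{lem:length} give
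\begin{equation}\label{eq:orders}
\sqrt g-2\leq\ell(t)\leq\sum_i\log_2|G_i| .
\end{equation}

If the monodromy group of $t$ is solvable, then so is each of its subquotients $G_i$. By a theorem of P\'alfy \cite{palfy} and Wolf \cite{wolf}, a solvable primitive permutation group of degree $d$ has order at most $d^{13/4}$. The right-hand side of \eqref{eq:orders} is then at most $\frac{13}{4}\log_2k$. This proves item \eqref{item:solvable}.

For item \eqref{item:alternating}, we use Mar\'oti's theorem \cite[Theorem 1.1]{maroti}. It states that a primitive permutation group of degree $d$ is of one of the following kinds:
\begin{itemize}
\item a subgroup of $\mathfrak S_m\wr\mathfrak S_s$ containing $\mathfrak A_m^s$, in the product action on $j$-element subsets, with $d=\binom mj^s$;
\item one of the Mathieu groups $M_{11},M_{12},M_{23},M_{24}$ in its $4$-transitive action;
\item a group of order less than $d^{1+\log_2d}$.
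\end{itemize}
If $G_i$ is of the first kind, then $m\leq M$ by our assumption, and $d_i\geq m^s\geq2^s$. Hence $|G_i|\leq(m!)^s\,s!\leq d_i^{M+\log_2d_i}$. Since $M\geq4$, the same bound holds in the other two cases. The right-hand side of \eqref{eq:orders} is therefore at most
\[
\sum_i(M+\log_2d_i)\log_2d_i\leq(M+\log_2k)\log_2k .\qedhere
\]
\end{proof}

\end{document}
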